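\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}{Remark}
\newenvironment{pf}{{\noindent\bf Proof:}}{{\hfill$\Box$}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Continuous Transonic Flows beyond the Critical Mass Flux\\
in Three-Dimensional Nozzles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We prove that steady potential flow in a general
three-dimensional nozzle can be continued past the critical mass flux without
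shocks. For every smooth nozzle with cylindrical ends there is a dichotomy.
Either the critical flux chokes a flat throat, and no flow has a larger flux,
or every slightly larger flux is carried by infinitely many transonic weak
solutions whose velocity is continuous up to the wall. These flows persist
under all small smooth changes of the wall. They also exist past every smooth
convex body of positive curvature, for free-stream speeds slightly above the
critical one. The main step is a Nash--Moser iteration across the sonic
surface, which solves the equation exactly in the subsonic region and leaves a
small defect of prescribed direction in the supersonic region. The defect is
then removed by convex integration.

\section{Introduction and Main Results}

The starting point of this paper is the work of Xie and Xin \cite{XX1,XX2} on
a problem from Bers's survey \cite{Bers}. They proved that a plane or axially
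symmetric nozzle carries a uniformly subsonic potential flow whenever the mass
flux is below a critical value, and that a weak subsonic-sonic flow is obtained
as the flux rises to that value. Du, Xin and Yan \cite{DXY} constructed the
subsonic flows without symmetry, as Dong and Ou \cite{DO} had done for flows
past bodies. The sonic limit was studied in \cite{CDSW,HWW}, and Wang and Xin
\cite{WX2} obtained Lipschitz subsonic-sonic flows in plane nozzles. All these
results end at the critical value.

Here we ask what happens just above it. Supersonic pockets are expected on the
wall, and an old question is whether the flow can remain continuous
\cite{Bers}. Morawetz \cite{M1} showed that a smooth plane flow with such a
pocket is destroyed by suitable, arbitrarily small changes of the wall. The
compensated compactness approach to flows with shocks \cite{M2,CSW} is
two-dimensional and assumes bounds on the approximate solutions. Smooth
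transonic flows have been found in special de Laval nozzles \cite{WX1} and in
the presence of an external force \cite{WeX}. We know of no existence theorem
above the critical value for a general three-dimensional nozzle or body. We
prove one, and the flows it provides are continuous.

Consider a polytropic gas with pressure $\rho^\gamma/\gamma$, where
$1<\gamma<2$, and put $k=(\gamma-1)/2$. Normalize the critical speed and
density to be $1$. For an irrotational flow with velocity $\nabla\Phi$ and
speed $q=|\nabla\Phi|$, Bernoulli's law reads
\[
\rho=g(q^2)=(1+k-kq^2)^{1/(2k)},\qquad q^2<(1+k)/k .
\]
The flow is subsonic where $q<1$ and supersonic where $q>1$. The mass flux
density $A(p)=g(|p|^2)p$ satisfies $|A(p)|\le1$, with equality exactly when
$|p|=1$. By a \emph{flow} in a smooth domain $D\subset\R^3$ we mean a function
$\Phi\in C^1(\bar D)$, with $q^2<(1+k)/k$, such that
\begin{equation}\label{weak}
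\int_D A(\nabla\Phi)\cdot\nabla\eta\,dx=0\qquad\text{for all }
\eta\in C_c^\infty(\bar D).
\end{equation}
This expresses conservation of mass and the slip condition on the wall. Thus
all our flows have continuous velocity and density. A \emph{subsonic-sonic
flow} will mean a flow with $q\le1$ and Lipschitz velocity.

A \emph{nozzle} is a smooth simply connected domain $D$ such that, for some
$L$, the set $D\cap\{|x_1|\le L\}$ is bounded and
\[
D\cap\{\pm x_1>L\}=\{\pm x_1>L\}\times\Sigma_\pm ,
\]
where $\Sigma_\pm$ are bounded plane domains. The mass flux $m$ of a flow is
the integral of $A(\nabla\Phi)\cdot e_1$ over a cross section of either end.
If $0\le m<\min|\Sigma_\pm|$, the associated \emph{far fields} are the
velocities $q_\pm e_1$ with $q_\pm<1$ and $g(q_\pm^2)q_\pm=m/|\Sigma_\pm|$. A
flow is \emph{transonic} if its velocity tends to these far fields and $q>1$
somewhere. Let $\cM$ be the set of fluxes $m\geq0$ of subsonic-sonic flows, and
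define the critical mass flux by
\[
\hat m=\sup\cM .
\]

A \emph{section} is a bounded component $\Sigma$ of the intersection of $D$
with a plane, which meets the wall transversally and separates the two ends.
Since $|A|\le1$, every flow satisfies $m\le|\Sigma|$. A section with unit
normal $e$ is a \emph{flat throat} if, along $\partial\Sigma$, the wall is
tangent to $e$ and has zero normal curvature in the direction $e$. The cross
sections of the two ends are examples.

\begin{thm}\label{ThNozzle}
For every nozzle $D$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] $\hat m$ is the area of a flat throat, and no flow has a larger
mass flux.
\item[(b)] There is $m^*>\hat m$ such that, for every $m\in(\hat m,m^*)$,
the nozzle carries infinitely many transonic flows of mass flux $m$, with
velocity continuous on $\bar D$. They have a common subsonic region, in which
their velocities coincide and are smooth. For each such $m$ the same is true
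in $\Psi(D)$, for every diffeomorphism $\Psi$ that equals the identity outside
a fixed ball and is sufficiently close to the identity in $C^\infty$.
\end{enumerate}
\end{thm}

For a flow past a body, let $m$ denote the free-stream speed, so that the far
field is $me_1$. Let $\cM$ now be the set of $m\in[0,1)$ for which there is a
subsonic-sonic flow with $\nabla\Phi-me_1\in L^2(D)$, and again put
$\hat m=\sup\cM$.

\begin{thm}\label{ThBody}
Let $D$ be the exterior of a smooth compact convex body with positive
principal curvatures. Then $\hat m<1$, and conclusion (b) holds with $m$ the
free-stream speed.
\end{thm}

Both theorems rest on the next result. It also shows that the obstruction to a
smooth transonic flow is smaller than any power of $m-\hat m$.

\begin{thm}\label{ThRelaxed}
Let $D$ be a nozzle for which (a) fails, or a domain as in Theorem
\ref{ThBody}. Fix an integer $P\ge30$. For every $m\ne\hat m$ close enough to
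$\hat m$ there are $\Phi\in C^{P-3}(\bar D)$, with the far fields associated
with $m$, and a continuous vector field $R$ of bounded support, such that
\[
\dv\big(A(\nabla\Phi)+R\big)=0\ \text{ in }D,\qquad
\partial_\nu\Phi=0,\quad R=0\ \text{ on }\partial D .
\]
The function $u=|\nabla\Phi|-1$ satisfies $u\le|m-\hat m|^{1/2}$. The field
$R$ is nonzero exactly at the points of $D$ where $u>0$, and at these points
\begin{equation}\label{cone}
|R|\le Cu^P,\qquad
\Big|\frac R{|R|}+\frac{\nabla\Phi}{|\nabla\Phi|}\Big|\le Cu .
\end{equation}
For $m>\hat m$, the flows in $D$ given by Theorems \ref{ThNozzle} and
\ref{ThBody} can be chosen with velocity within $C|m-\hat m|^{P/4}$ of
$\nabla\Phi$.
\end{thm}

Some comments on these statements follow.

\begin{rmk}
{\rm Let $D=\{x_2^2+x_3^2<f(x_1)^2\}$ be an axially symmetric nozzle, as in
\cite{XX2}, with $f$ smooth and constant near $\pm\infty$. If $f''>0$ wherever
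$f$ attains its minimum $b$, then (b) holds. Indeed, $\hat m\le\pi b^2$, while
a section with normal $e$ has area at least $\pi b^2/|e\cdot e_1|$. A flat
throat of area $\hat m$ would therefore be a disk at a minimum point of $f$
where $f''=0$.}
\end{rmk}

\begin{rmk}
{\rm Our notion of solution is the one used for the subsonic-sonic flows in
\cite[Theorem 3]{XX2}: conservation of mass, irrotationality, Bernoulli's law
and the slip condition. Our flows are in addition continuous, so they contain
no shocks. They are not claimed to be differentiable in the supersonic region,
nor to satisfy the momentum equations or distributional entropy inequalities
there. The existence of entropy solutions is therefore not settled here, and we
give no lower bound for $m^*-\hat m$. The restriction $\gamma<2$, which
includes all $\gamma\le5/3$, is used only in Proposition \ref{PropLip}.}
\end{rmk}

\begin{rmk}
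{\rm In \cite{XX2,DXY} the critical value is the first flux $m_c$ at which the
maximal speed reaches $1$. Clearly $m_c\le\hat m$, and no uniformly subsonic
flow has flux above $\hat m$. Our proof applies equally at $m_c$. Unless $m_c$
is the area of a flat throat, it gives continuous flows for all $m$ near
$m_c$.}
\end{rmk}

\begin{rmk}
{\rm Several tools are borrowed. Making the equation elliptic in the supersonic
region is the fictitious gas idea of Sobieczky, Yu, Fung and Seebass
\cite{SYFS}, who then redesign the wall. In our problem the wall is fixed, and
the error created by the fictitious gas has to be pushed away from the sonic
surface. For this we use tangential energy estimates as in \cite{KN} and a
Nash--Moser scheme \cite{Moser}. Lemma \ref{LemProp} follows Bony's propagation
of maxima \cite{Bony1}, and the boundary correction in Proposition
\ref{PropLip} is modelled on \cite{LTU}. The last section follows the method of
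Nash \cite{Nash} and of De Lellis and Sz\'ekelyhidi \cite{DS}. It uses four
waves with linearly dependent phases, and it needs three space dimensions.}
\end{rmk}

Section 2 fixes notation and treats the far fields. Section 3 contains the
regularity theory for subsonic-sonic flows, and Section 4 uses it to produce a
smooth critical flow. The pair $(\Phi,R)$ of Theorem \ref{ThRelaxed} is built
in Section 5. In Section 6 we remove $R$ and complete the proofs.

\section{Potential Flows and Their Far Fields}

From now on $D$ is a nozzle or the exterior of a body as in Theorem
\ref{ThBody}. Put $m_\infty=\min|\Sigma_\pm|$ in the first case and
$m_\infty=1$ in the second. Let $d$ be the distance to $\partial D$ and
$\nu=\nabla d$. Both are smooth, with bounded derivatives, in a collar
$\{d\le2d_0\}$. We write $\|\cdot\|_l$ for the norm of $H^l(D)$, and $c,C$ for
positive constants.

For vector fields, $F\equiv G$ means that $\int_D(F-G)\cdot\nabla\eta=0$ for
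all $\eta\in C_c^\infty(\bar D)$. Thus (\ref{weak}) reads
$A(\nabla\Phi)\equiv0$. In both geometries the gradients of these test
functions are dense among the square integrable gradients. So if $F-G\in L^2$,
any $\eta$ with $\nabla\eta\in L^2$ may be used.

Fix a smooth field $M\equiv0$ which, outside a bounded set, equals
$e_1/|\Sigma_\pm|$ for a nozzle and $e_1$ for a body. For $0\le m<m_\infty$
choose a smooth function $\Phi^\infty_m$, depending smoothly on $m$, which
equals $q_\pm x_1$, respectively $mx_1$, outside a fixed bounded set. Far out
we have $A(\nabla\Phi_m^\infty)=\sigma(m)M$, where $\sigma(m)=m$, respectively
$g(m^2)m$.

Let $\mu=\mu(|p|^2)=(1+k-k|p|^2)^{-1}$ be the inverse square of the sound
speed. Then
\begin{equation}\label{Aprime}
A'(p)=g\,(I-\mu\,p\otimes p),\qquad 1-\mu|p|^2=(1+k)\mu(1-|p|^2),
\end{equation}
and $\mu'=k\mu^2$, $\mu''=2k^2\mu^3$. The equation can be written as
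\begin{equation}\label{nondiv}
\Delta\Phi=\mu\,D^2\Phi(\nabla\Phi,\nabla\Phi).
\end{equation}
Integrating (\ref{Aprime}) along a segment gives, for $|p|,|\bar p|\le1$,
\begin{equation}\label{mono}
(A(p)-A(\bar p))\cdot(p-\bar p)\ge c\,(1-|\bar p|^2+|p-\bar p|^2)\,|p-\bar p|^2 .
\end{equation}

\begin{lem}\label{LemFar}
Let $\Phi$ be a subsonic-sonic flow realizing $m\in\cM$, with $m<m_\infty$.
Then $\|\nabla\Phi-\nabla\Phi_m^\infty\|_0\le C$, uniformly for $m$ in compact
subsets of $[0,m_\infty)$. Outside a large ball,
$\nabla\Phi-\nabla\Phi_m^\infty$ belongs to $H^l$ for every $l$. For a body,
$\|\nabla\Phi-me_1\|_{L^4}\le C$ uniformly for $m<1$.
\end{lem}
\begin{pf}
Put $\psi=\Phi-\Phi_m^\infty$. In a nozzle, integrate
$(A(\nabla\Phi)-A(q_+e_1))\cdot\nabla\psi$ over $\{t_1<x_1<t_2\}$ in the right
end. The first component of $A(\nabla\Phi)-A(q_+e_1)$ has mean zero on each
cross section. In the two boundary terms we may therefore subtract from $\psi$
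its mean, and so they are bounded. Now use (\ref{mono}). The left end is the
same. For a body, test $A(\nabla\Phi)\equiv\sigma M$ with $\Phi-mx_1$ to get
\[
\int_D(A(\nabla\Phi)-A(me_1))\cdot(\nabla\Phi-me_1)
=\sigma\int_D(M-e_1)\cdot(\nabla\Phi-me_1)\le C ,
\]
and use (\ref{mono}) again.

Being Lipschitz and square integrable, $\nabla\psi$ tends to zero at infinity.
There (\ref{nondiv}) is a uniformly elliptic homogeneous equation for $\psi$,
with a homogeneous Neumann condition. Summing the standard local estimates
gives the $H^l$ bounds.
\end{pf}

\section{Properties of Subsonic-Sonic Flows}

Let $\Phi\in C^{1,1}$ solve the equation with $q\le1$, and let $|e|=1$. The
Lipschitz function $h_e=1-e\cdot\nabla\Phi\ge0$ is a weak solution of
\begin{equation}\label{he}
\dv(a\nabla h_e)=0,\qquad a=A'(\nabla\Phi)\ge0 ,
\end{equation}
and $a$ is Lipschitz. We shall use the following comparison principle. If $b$
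is smooth, $\dv(a\nabla b)>0$ almost everywhere in a bounded open set, and
$b\le h_e$ on its boundary, then $b\le h_e$ inside. This follows by testing
with $(b-h_e)_+$.

\begin{lem}\label{LemProp}
Let $\Phi\in C^{1,1}_{loc}(\Omega)$ solve $\dv A(\nabla\Phi)=0$ with $q\le1$.
Suppose that $\nabla\Phi(x_0)=e$, where $x_0\in\Omega$ and $|e|=1$.
\begin{enumerate}
\item[(i)] $\nabla\Phi=e$ on the component $\Sigma$ of
$\Omega\cap\{(x-x_0)\cdot e=0\}$ containing $x_0$.
\item[(ii)] If $\Omega$ contains a slab parallel to this plane and containing
it, then $\nabla\Phi=e$ in the slab.
\item[(iii)] If $\Omega=D$ and $\Phi$ is a subsonic-sonic flow, then
$e\cdot\nu=0$ and $D^2d(e,e)=0$ on $\partial\Sigma$.
\end{enumerate}
\end{lem}
\begin{pf}
Choose coordinates $x=(t,y)\in\R\times\R^2$ with $x_0=0$ and $e=(1,0)$.

(i) Let $Z=\{h_e=0\}=\{\nabla\Phi=e\}$. Suppose that $\Sigma\not\subset Z$, and
take a point of $\Sigma\setminus Z$ very close to $\Sigma\cap Z$. Center at it
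an ellipsoid of revolution whose short axis is parallel to $e$ and avoids $Z$.
Increase the other two axes until the ellipsoid first touches $Z$, at a point
$z$. This point is not a pole. So if $\vartheta$ is a defining function of the
ellipsoid, positive inside, then $a\nabla\vartheta\cdot\nabla\vartheta>0$ at
$z$. For $r$ small and $\Lambda$ large,
\[
b=\eps\big(\exp(\Lambda(\vartheta-|x-z|^2))-\exp(-\Lambda r^2/2)\big)
\]
satisfies $\dv(a\nabla b)>0$ in $B_r(z)$. On $\partial B_r(z)$ it is positive
only where $\vartheta>r^2/2$, and there $h_e\ge c$. For small $\eps$,
comparison gives $h_e(z)\ge b(z)>0$, a contradiction.

(ii) Write $A(\nabla\Phi)=(A_t,A_y)$, so that $|A_y|^2\le2(1-A_t)$. For
$\eta\in C_c^\infty(\R^2)$ put $I(t)=\int\eta^2(1-A_t)\,dy$. Then $I(0)=0$ by
(i), and
\[
|I'|=2\Big|\int\eta\nabla\eta\cdot A_y\,dy\Big|
\le2\sqrt2\,\|\nabla\eta\|_{L^2}\,I^{1/2}.
\]
Hence $I(t)\le2t^2\|\nabla\eta\|^2_{L^2}$. In $\R^2$ there are cutoffs
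$\eta\to1$ with $\|\nabla\eta\|_{L^2}\to0$. Thus $A_t=1$, that is,
$\nabla\Phi=e$.

(iii) The slip condition gives $e\cdot\nu=0$. Work near a point of
$\partial\Sigma$, normalize $\Phi=0$ on $\Sigma$, and put
$\kappa=D^2d(e,e)$. On the slice $\Sigma_t$ of $D$ at height $t$, the function
$v=\Phi(t,\cdot)-t$ is $O(t^2)$, and $\nabla\Phi-e=O(t)$. By (\ref{nondiv}),
$\Delta_yv=O(t)$ for almost every $t$. By the slip condition, the inner normal
derivative of $v$ on $\partial\Sigma_t$ is $-\kappa t+O(t^2)$. Apply Green's
formula to $v$ and a fixed test function $\eta(y)$, divide by $t$, and let
$t\to0$. This gives
\[
\Big|\int_{\partial\Sigma}\kappa\eta\Big|\le C\int_\Sigma|\eta| ,
\]
with $C$ independent of $\eta$. Concentrating $\eta$ near $\partial\Sigma$
shows that $\kappa=0$.
\end{pf}

Call a subsonic-sonic flow realizing $m\in\cM$ \emph{regular} if $m<m_\infty$
and $q<1$ in the open set $D$. Sonic points on the wall are allowed.

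\begin{lem}\label{LemSmooth}
A regular flow satisfies $1-q\ge cd$ near the wall. It belongs to
$C^\infty(\bar D)$, and $\nabla\Phi-\nabla\Phi_m^\infty\in H^l(D)$ for all $l$.
\end{lem}
\begin{pf}
Since $|\nu\cdot\nabla\Phi|\le Cd$, we have $a\nu\cdot\nu\ge c$ in a thin
collar $\{d\le d_1\}$. For large $\Lambda$, the function
$b=\eps(\exp(\Lambda d)-1)$ satisfies $\dv(a\nabla b)>0$ there. On $\{d=d_1\}$
and near infinity we have $h_e\ge1-q\ge c$. So for small $\eps$, comparison
gives $h_e\ge b$ for every unit vector $e$. Hence $1-q\ge cd$. With
(\ref{Aprime}) and $|\nu\cdot\nabla\Phi|\le Cd$ this yields
\begin{equation}\label{grushin}
a\xi\cdot\xi\ge c\big(d|\xi|^2+(\xi\cdot\nu)^2\big)\qquad\text{near the wall.}
\end{equation}

Only smoothness at the wall remains to be shown. In local coordinates $(y,t)$
with $t=d$, the equation is $\int B(y,t,\nabla\Phi)\cdot\nabla\eta=0$, with $B$
smooth and no boundary condition on $\eta$. The matrix
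$\partial_pB(y,t,\nabla\Phi)$, again denoted by $a$, is Lipschitz and satisfies
(\ref{grushin}). Extend it to all $y\in\R^2$ with these properties.

Let $P_\lambda$ be the Littlewood--Paley projection in $y$ to frequencies of
size $\lambda\ge1$. We use the following consequence of Bony's
paralinearization theorem and the usual commutator estimate
(\cite{Bony2}, \cite[Chapter 2]{BCD}). If $F$ is smooth, $F(0)=0$, and
$U\in H^\varsigma(\R^2)$ is bounded and Lipschitz, with $\varsigma\geq1$, then
\begin{equation}\label{bony}
\|P_\lambda F(U)-F'(U)P_\lambda U\|_{L^2}
\le C\lambda^{-\varsigma-5/6}\|U\|_{H^\varsigma},
\end{equation}
where $C$ depends on $F$, $\varsigma$ and $\|U\|_{W^{1,\infty}}$.

Suppose that $\nabla\Phi\in L^2_tH_y^\varsigma$ locally, as is true for
$\varsigma=1$. Let $\chi$ be a cutoff and $f=P_\lambda(\chi\Phi)$. Apply
(\ref{bony}) for each $t$, including the cutoffs and the coordinates among the
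components of $U$. Commuting a smooth cutoff with $P_\lambda$ gains a factor
$\lambda^{-1}$, so
\[
\|P_\lambda(\chi B)-a\nabla f\|_{L^2}\le C\lambda^{-\varsigma-5/6}.
\]
Also $\|P_\lambda(B\cdot\nabla\chi)\|_{L^2}\le C\lambda^{-\varsigma}$ and
$\|f\|_{L^2}\le C\lambda^{-1}\|\nabla f\|_{L^2}$. Testing the equation with
$\chi P_\lambda f$ therefore gives
\[
\int t|\nabla f|^2+|\partial_tf|^2\le C\lambda^{-\varsigma-5/6}\|\nabla f\|_{L^2}.
\]
Apply the elementary inequality
$\int_0^\infty|z|^2\le Ch^{-1}\int_0^\infty t|z|^2+Ch^2\int_0^\infty|z'|^2$ to
$z=\nabla_yf$, with $h=\lambda^{-2/3}$. It shows that the left side above is at
least $c\lambda^{-2/3}\|\nabla f\|_{L^2}^2$. Hence
$\|\nabla f\|_{L^2}\le C\lambda^{-\varsigma-1/6}$, and $\varsigma$ can be
replaced by $\varsigma+1/7$.

It follows that all tangential derivatives of $\nabla\Phi$ are locally in
$L^2$. Since $\partial_t\nabla\Phi$ is bounded, interpolation shows that they
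are continuous. As $a_{33}\ge c$, the equation expresses $\partial_t^2\Phi$
through these derivatives, and repeated differentiation gives smoothness. The
last assertion follows from Lemma \ref{LemFar}.
\end{pf}

\begin{prop}\label{PropLip}
There is a constant $C$, depending only on $D$ and $\gamma$, such that every
regular flow satisfies $|D^2\Phi|\le C$.
\end{prop}
\begin{pf}
Otherwise there are regular flows $\Phi_n$ for which the maximum $\Lambda_n$ of
the operator norm of $D^2\Phi_n$ tends to infinity. It is attained at some
$x_n\in\bar D$, because $D^2\Phi_n\to0$ at infinity. Put
\[
v_n(x)=\Lambda_n\big(\Phi_n(x_n+x/\Lambda_n)-\Phi_n(x_n)\big).
\]
Along a subsequence, the rescaled domains $D_n$ converge to $\R^3$ or to a half
space, and $v_n\to v$ locally in $C^1$. In the second case extend $v$ by even
reflection. Then $v$ solves (\ref{nondiv}) in $\R^3$, with $|\nabla v|\le1$ and
$-I\le D^2v\le I$. In each of the two cases below, $p$, $H$ and $T$ denote the
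first, second and third derivatives of the function considered.

\step{Case 1: $|\nabla v|<1$ everywhere.} Then $v$ is smooth, and Schauder
estimates up to the boundary give $D^2v_n(0)\to D^2v(0)$. Replacing $v$ by $-v$
if necessary, we have $He=e$ at the origin for some unit vector $e$. Work at
that point. Write $p=te+p'$ with $p'\perp e$, and let $T_e=T(e,\cdot,\cdot)$.

The function $|\xi|^2-H(x)(\xi,\xi)\ge0$ vanishes at $(x,\xi)=(0,e)$. Its first
variation gives $T_ee=0$. Its second variation in the direction $(y,z)$ gives
$D^2H_{ee}(y,y)\le4|z|^2-4z\cdot T_ey$. Take $z=T_ey/2$. Since
$I-\mu p\otimes p\ge0$, we obtain
\[
\tr\big((I-\mu p\otimes p)D^2H_{ee}\big)\le-(1-\mu|p'|^2)|T_e|^2\le-\mu t^2|T_e|^2 .
\]
Differentiating (\ref{nondiv}) twice in the direction $e$ shows that the left
side equals
\[
(4t^2\mu''+2\mu')H(p,p)+4t\mu'\big(T_e(p',p')+2t\big)+2\mu .
\]
Put $\alpha=\mu t^2$ and $\beta=\mu|p'|^2\le1$. Use $H(p,p)\ge t^2-|p'|^2$ and
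$\mu t^2|T_e|^2-4k\mu\beta|t||T_e|\ge-4k^2\beta^2\mu$. After division by $\mu$,
\[
0\ge2-2k\beta-4k^2\beta^2+\alpha\big(10k+8k^2(\alpha-\beta)\big)\ge2-2k-4k^2 .
\]
This is false, because $0<k<1/2$.

\step{Case 2: $v$ has a sonic point.} By Lemma \ref{LemProp}, $\nabla v$ is a
constant unit vector $e$. We now work with $v_n$ on $B_5\cap D_n$, where
$p=e+o(1)$ uniformly as $n\to\infty$. Changing signs along a subsequence, we
may assume that $\tr H(0)\ge0$. Let $d$ and $\nu$ refer to $D_n$. The
derivatives of $d$ of order at least two are $o(1)$. If $D_n\to\R^3$, all terms
containing $d$ are to be omitted.

The linearized operator
\[
\cL f=\Delta f-\mu D^2f(p,p)-\big(2\mu'H(p,p)p+2\mu Hp\big)\cdot\nabla f
\]
has bounded coefficients and satisfies $\cL p=0$. Moreover
\begin{align*}
\cL H_{ij}={}&2\mu'\big[(Hp)_iT(p,p,e_j)+(Hp)_jT(p,p,e_i)\big]\\
&+2\mu\big[T(He_i,p,e_j)+T(He_j,p,e_i)\big]+O(1).
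\end{align*}
Set
\[
N=H+2I+\nu\otimes(D^2d\,p)+(D^2d\,p)\otimes\nu,\qquad F=\tfrac12|N|^2 ,
\]
where $|\cdot|$ is the Frobenius norm. Then $\frac12I\le N\le4I$,
$\nabla N=\nabla H+o(1)$ and $\cL N=\cL H+o(1)$.

Let $s=p/|p|$, and split $T=T_0\,s\otimes s\otimes s+T'$ with $T_0=T(s,s,s)$.
Since $I-\mu p\otimes p\ge I-s\otimes s$,
\begin{align*}
\cL F&\ge\tfrac16|T'|^2+\kappa\,(Hs\cdot Ns)\,T_0-C|T'|-C,\\
\partial_sF&=N(s,s)\,T_0+O(|T'|+1),
\end{align*}
where $\kappa=4(\mu|p|+\mu'|p|^3)\in[4,6]$ for large $n$. The uncontrolled
derivative $T_0$ is removed by a bounded drift. With
$\beta=\kappa(Hs\cdot Ns)/N(s,s)$ and $\cL'=\cL-\beta\partial_s$, we get
$\cL'F\ge-C$, where $C$ depends only on $\gamma$.

Write $Hs=hs+h'$ with $h'\perp s$, and let $H''$ be the restriction of $H$ to
$s^\perp$. Then $\beta=\kappa\big(h+|h'|^2/(h+2)\big)+o(1)$. The function
$w=-e\cdot(p-e)+4|p-e|^2$ is $o(1)$, and
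\begin{align*}
\cL'w&\ge\beta h+8(|H|^2-|Hs|^2)-o(1)\\
&\ge\kappa(h^2-|h'|^2)+8(|h'|^2+|H''|^2)-o(1)\ \ge\ |H|^2-o(1).
\end{align*}

Next consider the wall. Differentiating $\nu\cdot p=0$ once along the wall
shows that $\nu$ is an eigenvector of $N$, and that $H(\tau,\nu)=o(1)$ for unit
tangent vectors $\tau$. Differentiating twice gives $T(\tau,\tau',\nu)=o(1)$.
The normal derivative of (\ref{nondiv}) then gives $T(\nu,\nu,\nu)=o(1)$.
Consequently $\partial_\nu F=o(1)$ and $\partial_\nu w=o(1)$. Also
$x\cdot\nu\le o(1)$ on the wall, since $0\in\bar D_n$.

Fix a large $K$, and let
\[
W=F+Kw-|x|^2+\eps_nd .
\]
If $\eps_n\to0$ slowly enough, then $\partial_\nu W>0$ on the wall. On $|x|=5$
we have $W<0<W(0)$, since $F\le24$. So $W$ has its maximum at an interior point
$x'$, and there $0\ge\cL'W\ge K|H|^2-C$. Finally
$F=6+2\tr H+\frac12|H|^2+o(1)$, and $|H(0)|\ge1$. Therefore
\[
\tfrac{13}2-o(1)\le W(0)\le W(x')\le6+CK^{-1/2}+o(1).
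\]
This is a contradiction when $K$ is large.
\end{pf}

\section{Existence of a Smooth Critical Flow}

\begin{prop}\label{PropCrit}
Let $D$ be a nozzle for which (a) fails, or a domain as in Theorem
\ref{ThBody}. Then $\hat m<m_\infty$, and $\hat m$ is realized by a regular
flow $\hat\Phi$.
\end{prop}
\begin{pf}
First let $D$ be a nozzle. The cross sections of the ends are flat throats, so
$\hat m<m_\infty$. Suppose that a subsonic-sonic flow of flux $m\in\cM$ has a
sonic point in $D$, and let $\Sigma$ be given by Lemma \ref{LemProp}. It is
bounded, because the far fields are subsonic, and it meets the wall
orthogonally. Since $D$ is simply connected, $\Sigma$ divides $D$ into two
parts. The flux through $\Sigma$ is $|\Sigma|>0$, so neither part is bounded.
Thus $\Sigma$ is a flat throat and $m=|\Sigma|\ge\hat m$, which is alternative
(a). We conclude that all these flows are regular.

For a body, the intersection of a plane with $D$ is connected and unbounded.
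By Lemmas \ref{LemFar} and \ref{LemProp}, all flows realizing some $m\in\cM$
are again regular.

In either case, take $m_n\in\cM$ with $m_n\to\hat m$. By Proposition
\ref{PropLip}, a subsequence of the corresponding flows converges locally in
$C^1$ to a subsonic-sonic flow $\hat\Phi$. If $\hat m<m_\infty$, Lemma
\ref{LemFar} shows that $\hat\Phi$ realizes $\hat m$, and so it is regular.

It remains to exclude $\hat m=1$ for a body. In that case
$\nabla\hat\Phi-e_1$ is Lipschitz and belongs to $L^4$, so it tends to zero at
infinity. Suppose that there is a sonic point in $D$. The plane of Lemma
\ref{LemProp} is then normal to $e_1$, and it misses the body by (iii). By (ii),
$\nabla\hat\Phi=e_1$ up to the nearest parallel plane that touches the body.
This violates the slip condition at the point of contact.

Hence $a>0$ and $h=h_{e_1}>0$ in $D$, while $h\to0$ at infinity. Let $B$ be a
large ball containing the body, and $t=\min_{\partial B}h$. Put $\eta=t/2$ in
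$B$ and $\eta=(\min(h,t)-t/2)_+$ outside $B$. This function is Lipschitz,
has compact support, and is constant near the body. By smoothing $\eta$ we may
use $\partial_1\eta$ as a test function in (\ref{weak}), and we find
\[
0=\int_Da\nabla h\cdot\nabla\eta=\int_Da\nabla\eta\cdot\nabla\eta .
\]
So $\eta$ is constant, which is absurd.
\end{pf}

\section{Relaxed Flows near the Critical Mass Flux}

In this section we construct the pair $(\Phi,R)$ of Theorem \ref{ThRelaxed}.
The linearized equation is of mixed type, and we do not invert it. We solve it
up to an error supported inside the supersonic region, away from the sonic
surface. These errors are later dominated by terms of the right direction
which we add on purpose. The construction has six steps.

\step{Step 1. Geometry near the sonic set.} The sonic set of $\hat\Phi$ is a
compact subset of the wall. On it, $\nu\cdot\nabla\hat\Phi=0$ and, by Lemma
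\ref{LemSmooth}, $\partial_\nu|\nabla\hat\Phi|\le-c$. For a vector field $p$
put
\[
u=|p|-1,\qquad s=p/|p|,\qquad Y=\nu-(\nu\cdot s)s .
\]
By continuity there are small constants $u_*,c_*,\eta_*>0$ with the following
property. If $\|p-\nabla\hat\Phi\|_{C^1}\le\eta_*$, then $V=\{u>-u_*\}$ is a
bounded subset of $\{d<d_0\}$, and
\begin{equation}\label{transv}
|\nu\cdot s|\le\tfrac1{10},\qquad Y\cdot\nabla u\le-c_*\qquad\text{in }V .
\end{equation}
We may decrease $\eta_*$ further when needed.

For small $h>0$ and $f\in H^1(D)$ we claim that
\begin{equation}\label{band}
\int_{\{|u|\le2h\}}f^2\le Ch\big(\|f\|_0^2+\|f\|_0\|Y\cdot\nabla f\|_{L^2(V)}\big).
\end{equation}
Let $\vartheta(u)=2h-u$ on $[-2h,2h]$. Let $\vartheta$ be linear on
$[-u_*,-2h]$, continuous, and zero outside $[-u_*,2h]$. Since $Y\cdot\nu\ge0$
and $\nu$ points inward, $\int_D\dv(\vartheta(u)f^2Y)\le0$. In the band
$\{|u|<2h\}$ we have $\vartheta'(u)Y\cdot\nabla u\ge c_*$. Elsewhere
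$|\vartheta'|\le Ch$, and everywhere $0\le\vartheta\le4h$. This proves
(\ref{band}).

\medskip
The linear result that we need is the following.

\begin{lem}\label{LemLin}
Let $\delta>0$ be small. Suppose that
\[
\|p-\nabla\hat\Phi\|_{C^1}\le\eta_*,\qquad
|\nabla^lp|\le K_l\delta^{1-l}\ \ (l\ge1),\qquad
\|G\|_l\le K_l\delta^{P-l}\ \ (l\ge0).
\]
Then there are a function $\psi$ and vector fields $J$ and $E$ such that
\[
A'(p)\nabla\psi+J+G\equiv E,\qquad J\cdot\nu=0,\qquad
\operatorname{supp}J\subset\{u\ge\delta^{4/5}\},
\]
and, for all $l\ge0$,
\[
\|\nabla\psi\|_l+\|J\|_l+\|E\|_l\le C_l\delta^{P-1-l},\qquad
\|E\|_0\le C\delta^{2P}.
\]
Each constant depends on finitely many of the $K_l$, and not on $\delta$.
\end{lem}

Steps 2--4 prove this lemma.

\step{Step 2. A fictitious elliptic problem.} Let $\beta\ge0$ be a smooth
function with $\beta(t)=0$ for $t\le-2$ and $\beta(t)=2+t$ for $t\ge-1$. Set
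\[
\omega=\delta+|u|,\qquad b=\Lambda\delta\beta(u/\delta),\qquad
\Pi=I-\nu\otimes\nu,\qquad \tilde a=A'(p)+b\,\Pi .
\]
Then $b$ is supported in $V$, $b\le C\omega$, and $b\ge\Lambda\omega/2$ where
$u\ge-\delta$. The $l$-th derivatives of $b$ and $\tilde a$ are
$O(\delta^{1-l})$ for $l\ge1$.

Let $\xi^\perp$ be the part of $\xi$ orthogonal to $s$. In $V$ we have
$|\Pi\xi|^2\ge\frac13(\xi\cdot s)^2-|\xi^\perp|^2$. By (\ref{Aprime}), the
eigenvalue of $A'(p)$ along $s$ is comparable to $-u$. Fix $\Lambda$ large, and
then take $\eta_*$ and $\delta$ so small that $b$ is small. This gives
\begin{equation}\label{coercive}
\tilde a\xi\cdot\xi\ge c(\omega|\xi|^2+|\xi^\perp|^2)\ \text{ in }V,\qquad
\tilde a\ge cI\ \text{ outside }V .
\end{equation}
In particular $\tilde a\nu\cdot\nu\ge c$ in the collar. Moreover
$\cE(f)=\int_D\tilde a\nabla f\cdot\nabla f$ controls both
$\int_D\omega|\nabla f|^2$ and $\int_V(Y\cdot\nabla f)^2$.

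For any $G\in\bigcap_lH^l$, the Lax--Milgram theorem and elliptic regularity
give $\psi$ with $\nabla\psi\in\bigcap_lH^l$ and
\begin{equation}\label{fict}
\tilde a\nabla\psi+G\equiv0,\qquad \cE(\psi)\le C\int_D\omega^{-1}|G|^2 .
\end{equation}

\step{Step 3. Higher derivatives.} Let $Z_i=e_i-\zeta(d)\nu_i\nu$ for
$i=1,2,3$, where $\zeta=1$ on $[0,d_0]$ and $\zeta=0$ near $[2d_0,\infty)$.
These vector fields are tangent to the wall, and we regard them as derivations.
For products $Z^\alpha$ of $|\alpha|$ of them, define
\[
N_l(\psi)^2=\sum_{|\alpha|\le l}\delta^{2|\alpha|}\cE(Z^\alpha\psi),\qquad
N_l^*(G)^2=\sum_{|\alpha|\le l}\delta^{2|\alpha|}\int_D\omega^{-1}|Z^\alpha G|^2 .
\]
If $F\equiv0$ and $Z$ is tangent to the wall, then testing with $Z\eta$ gives
$ZF-(F\cdot\nabla)Z+(\dv Z)F\equiv0$. Applying this repeatedly to
(\ref{fict}), we get $\tilde a\nabla Z^\alpha\psi+G_\alpha\equiv0$, where
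\[
|G_\alpha|\le C\sum_{|\alpha'|\le|\alpha|}|Z^{\alpha'}G|
+C\sum_{|\alpha'|<|\alpha|}\delta^{1+|\alpha'|-|\alpha|}|\nabla Z^{\alpha'}\psi| .
\]
Since $\delta^2/\omega\le\omega$, the energy estimate and induction on $l$ give
\begin{equation}\label{tang}
N_l(\psi)\le C_lN_l^*(G).
\end{equation}

Outside the collar the $Z_i$ are the coordinate derivatives. Inside it they
span $\nu^\perp$, and the equation can be solved for $\partial_\nu^2\psi$
because $\tilde a\nu\cdot\nu\ge c$. The $l$-th derivatives of the coefficients
are $O(\delta^{-l})$. Induction on the number of normal derivatives gives
\begin{equation}\label{full}
\delta^l\|\nabla\psi\|_l\le C_l\Big(\delta^{-1/2}N_l(\psi)
+\sum_{j\le l}\delta^j\|G\|_j\Big).
\end{equation}

\step{Step 4. Moving the error away from the sonic surface.} Let
$h=\delta^{4/5}$. Fix a smooth function $0\le\chi\le1$ with $\chi(t)=1$ for
$t\le1$ and $\chi(t)=0$ for $t\ge2$. Starting from $G_0=G$, let $\psi_i$ solve
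(\ref{fict}) with source $G_i$, and put
\[
G_{i+1}=-\chi(u/h)\,b\,\Pi\nabla\psi_i,\qquad
J_i=(1-\chi(u/h))\,b\,\Pi\nabla\psi_i .
\]
Then $A'(p)\nabla\psi_i+J_i+G_i\equiv G_{i+1}$.

The factor $\chi(u/h)b$ is supported in $\{|u|\le2h\}$, where $\omega\le3h$,
and its $l$-th derivatives are $O(\omega\delta^{-l})$. On this set the
components of $\Pi\nabla\psi_i$ are $Z_1\psi_i,Z_2\psi_i,Z_3\psi_i$. Hence
\[
N_l^*(G_{i+1})^2\le Ch\sum_{1\le|\alpha|\le l+1}\delta^{2|\alpha|-2}
\int_{\{|u|\le2h\}}|Z^\alpha\psi_i|^2 .
\]
For $f=Z^\alpha\psi_i$ in this sum, (\ref{coercive}) gives
\[
\|f\|_0\le C\delta^{1/2-|\alpha|}N_l(\psi_i),\qquad
\|Y\cdot\nabla f\|_{L^2(V)}\le C\delta^{-|\alpha|}N_{l+1}(\psi_i).
\]
By (\ref{band}) and (\ref{tang}),
\begin{equation}\label{gain}
N_l^*(G_{i+1})^2\le C_lh^2\delta^{-3/2}N_{l+1}(\psi_i)^2
\le C_l\delta^{1/10}N_{l+1}^*(G_i)^2 .
\end{equation}

Take $n=20(P+1)$, and set $\psi=\sum_{i<n}\psi_i$, $J=\sum_{i<n}J_i$ and
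$E=G_n$. Since $N_l^*(G)\le C_l\delta^{P-1/2}$, estimate (\ref{gain}) gives
$\|E\|_0\le C\delta^{2P}$, and also $N_l(\psi_i)\le C_l\delta^{P-1/2}$ for
$i<n$. The fields $G_{i+1}$ and $J_i$ are products of $\nabla\psi_i$ with
matrices whose $l$-th derivatives are $O(\delta^{-l})$. The remaining bounds
therefore follow from (\ref{full}) by induction on $i$. Lemma \ref{LemLin} is
proved.

\step{Step 5. The nonlinear iteration.} Extension to $\R^3$ followed by a
frequency cutoff gives smoothing operators $S_\delta$ on $D$ with
\[
\|S_\delta f\|_{l'}\le C\delta^{l-l'}\|f\|_l,\qquad
\|f-S_\delta f\|_l\le C\delta^{l'-l}\|f\|_{l'}\qquad(l\le l').
\]
Start from $R_0=0$ and
\[
\Phi_0=\hat\Phi+\Phi_m^\infty-\Phi_{\hat m}^\infty,\qquad
E_0=A(\nabla\Phi_0)-A(\nabla\hat\Phi)-(\sigma(m)-\sigma(\hat m))M .
\]
Then $A(\nabla\Phi_0)\equiv E_0$. Near infinity, $E_0$ is a second difference
of $A$ with increments $\nabla\Phi^\infty_m-\nabla\Phi^\infty_{\hat m}$ and
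$\nabla\hat\Phi-\nabla\Phi_{\hat m}^\infty$. So Lemma \ref{LemSmooth} gives
$\|E_0\|_{8P}\le C_*|m-\hat m|$. Define
\[
\delta_0^P=2C_*|m-\hat m|,\qquad\delta_j=\delta_0^{(6/5)^j}\quad(j\ge-1).
\]
For $\delta_0$ small we construct $\Phi_j=\Phi_0+\sum_{i<j}\psi_i$, $R_j$ and
$E_j$ such that
\begin{equation}\label{induct}
A(\nabla\Phi_j)+R_j\equiv E_j,\qquad\|E_j\|_0\le\delta_j^P,\qquad
\|E_j\|_{8P}\le\delta_{j-1}^{-8P},
\end{equation}
and $\|\nabla\psi_i\|_l\le C_l\delta_i^{P-1-l}$ for all $l$ and all $i<j$.
Here the $\psi_i$ denote new functions, normalized to vanish at a fixed point.

Suppose that this has been done up to the index $j$, and write
$v_j=\nabla\Phi_j-\nabla\Phi_0$. Then $\|v_j\|_{P-2}\le C\delta_0\le1$. Put
\[
p_j=\nabla\Phi_0+S_{\delta_j}v_j,\qquad u_j=|p_j|-1,\qquad
\chi_j=1-\chi(u_j/\delta_j),\qquad r_j=-\delta_j^P\,d\,\chi_j\,p_j .
\]
Lemma \ref{LemLin} applies with $\delta=\delta_j$, $p=p_j$ and
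$G=S_{\delta_j}E_j+r_j$. The constants $K_l$ use only the bounds
$\|v_j\|_3\le1$ and $\|E_j\|_0\le\delta_j^P$, so they depend neither on $j$ nor
on $\delta_0$. Denote the resulting objects by $\psi_j$, $J_j$ and $E_j'$.

Since $J_j\cdot\nu=0$, we have the identity
\[
J_j+\curl(d\,\nu\times J_j)=d\curl(\nu\times J_j).
\]
The field $d\,\nu\times J_j$ vanishes on the wall, so
$J_j\equiv d\curl(\nu\times J_j)$. Define
\begin{gather*}
R_{j+1}=R_j+r_j+d\curl(\nu\times J_j),\qquad
E_{j+1}=(E_j-S_{\delta_j}E_j)+E_j'+Q_j,\\
Q_j=A(\nabla\Phi_j+\nabla\psi_j)-A(\nabla\Phi_j)-A'(p_j)\nabla\psi_j .
\end{gather*}
The first relation in (\ref{induct}) then holds for $j+1$.

By Sobolev embedding, $|\nabla\psi_j|\le C\delta_j^{P-3}$ and
$|\nabla\Phi_j-p_j|\le C\delta_j^{P-4}$. Hence
\[
\|E_{j+1}\|_0\le C\big(\delta_j^{4P/3}+\delta_j^{2P}+\delta_j^{2P-5}\big)
\le\delta_j^{6P/5}=\delta_{j+1}^P .
\]
The $H^{8P}$ norms of $v_j$, $S_{\delta_j}v_j$, $\nabla\psi_j$ and $E_j'$ are
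$O(\delta_j^{-7P-1})$. By the Moser product and composition estimates, so is
that of $Q_j$. Thus
\[
\|E_{j+1}\|_{8P}\le C\delta_{j-1}^{-8P}+C\delta_j^{-7P-1}\le\delta_j^{-8P}.
\]
This closes the induction.

The $v_j$ converge in $H^{P-2}$, and the $R_j$ converge uniformly. The limits
satisfy $\Phi\in C^{P-3}(\bar D)$, $A(\nabla\Phi)+R\equiv0$, and
\begin{equation}\label{limit}
\|\nabla\Phi-\nabla\Phi_0\|_{P-2}\le1,\qquad
|\nabla\Phi-p_j|\le C\delta_j^{P-4}.
\end{equation}
In particular $\Phi$ has the required far fields, and
$u=|\nabla\Phi|-1\le C\delta_0^{P-4}\le|m-\hat m|^{1/2}$.

\step{Step 6. The direction of the defect.} We have
\[
R=d\sum_{j\ge0}\big(-\delta_j^P\chi_jp_j+\curl(\nu\times J_j)\big).
\]
So $R$ has bounded support and vanishes on the wall, and therefore
$\partial_\nu\Phi=0$ there. Put $S=\sum_j\delta_j^P\chi_j$. By (\ref{limit}),
$u\ge\delta_j/2$ on the support of $\chi_j$. At a point where $u>0$ we have
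$\chi_j=1$ for all large $j$. Hence $S>0$ exactly where $u>0$, and
\[
S\le Cu_+^P,\qquad\sum_j\delta_j^P\chi_j|p_j-\nabla\Phi|\le CuS .
\]

It remains to compare the fields $J_j$ with $S$. First, $J_0=0$, because
$u_0\le C|m-\hat m|<\delta_0^{4/5}$. For $j\ge1$, on the support of $J_j$,
\[
u_j\ge\delta_j^{4/5}=\delta_{j-1}^{24/25}\ge4\delta_{j-1},
\]
and so $\chi_{j-1}=1$ there by (\ref{limit}). Since $P\ge30$,
\[
|\curl(\nu\times J_j)|\le C\delta_j^{P-4}\chi_{j-1}
\le C\delta_{j-1}^{P+1}\chi_{j-1}\le Cu\,\delta_{j-1}^P\chi_{j-1}.
\]
Summing over $j$, we obtain
\[
R=-d\,S\,\big(\nabla\Phi+O(u)\big).
\]
This gives (\ref{cone}), and proves all of Theorem \ref{ThRelaxed} except its
last sentence.

\section{Continuous Transonic Flows}

Oscillations in a supersonic flow lower the mean mass flux along the velocity.
They can therefore absorb a defect that points against the velocity. In this
section $u=|\nabla\Phi|-1$, $s=\nabla\Phi/|\nabla\Phi|$ and $r=R/|R|$.

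\begin{prop}\label{PropCI}
There are $\eps_1,u_1,C>0$, depending only on $\gamma$, with the following
property. Let $\Phi\in C^1(\bar D)$, and let $R$ be a continuous field of
bounded support which vanishes on $\partial D$. Suppose that, wherever
$R\ne0$,
\[
0<u\le u_1,\qquad|R|\le u^8,\qquad|r+s|\le\eps_1\sqrt u .
\]
Then for every $\eps>0$ there are $\Phi^\eps\in C^1(\bar D)$ and a continuous
field $U^\eps$ such that
\begin{gather*}
A(\nabla\Phi^\eps)=A(\nabla\Phi)+R+\curl U^\eps,\qquad\curl U^\eps\equiv0,\\
|\Phi^\eps-\Phi|+|U^\eps|\le\eps,\qquad
|\nabla\Phi^\eps-\nabla\Phi|\le C|R|^{1/2}.
\end{gather*}
\end{prop}
\begin{pf}
We first choose $\eps_1$ small, and then $u_1$.

\step{Step 1. Four waves.} Fix a vector $p=(1+u)s$ with $|s|=1$ and
$0<u\le2u_1$, and a unit vector $r$ with $|r+s|\le2\eps_1\sqrt u$. Let
$\tau=(\mu|p|^2-1)^{1/2}$, which is comparable to $\sqrt u$. For unit vectors
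$\omega,\omega'\perp s$ put $\xi=s+\tau\omega$ and $\xi'=s+\tau\omega'$. Direct
computation gives
\begin{equation}\label{null}
A'(p)\xi\cdot\xi'=-g\tau^2(1-\omega\cdot\omega'),\qquad
\tfrac12A''(p)[\xi,\xi]=-\beta_1s-\beta_2\tau\omega ,
\end{equation}
where
\[
\beta_1=-|p|\big((3+\tau^2)g'+2|p|^2g''\big)=\tfrac{\gamma+1}2+O(u),\qquad
\beta_2=-2|p|g'=1+O(u).
\]

Take any unit vector $\omega_1\perp s$, and let $\omega_2=s\times\omega_1$,
$\omega_3=-\omega_1$, $\omega_4=-\omega_2$. Put $\xi_j=s+\tau\omega_j$ and
$b_j=\frac12A''(p)[\xi_j,\xi_j]$. Define $\alpha_j>0$ by
\[
\frac{\alpha_j^2}2=-\frac{r\cdot s}{4\beta_1}-\frac{r\cdot\omega_j}{2\beta_2\tau}
=\frac{1+O(\eps_1+u)}{4\beta_1}.
\]
Then $\sum_j\frac12\alpha_j^2b_j=r$. Choose the phases
\[
\Theta_1=\lambda\xi_1\cdot x+\tfrac\pi2,\qquad
\Theta_j=\lambda\xi_j\cdot x\quad(j=2,3,4).
\]
Since $\xi_1+\xi_3=\xi_2+\xi_4$, we have
$\Theta_1+\Theta_3-\Theta_2-\Theta_4=\pi/2$. The four phases therefore cannot
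all lie at distance less than $\pi/8$ from $\pi/2+\pi\mathbb Z$. Hence
$\sum_j\cos^2\Theta_j\ge\sin^2(\pi/8)>1/7$ everywhere.

Let $c_j=\frac12\alpha_j^2(b_j\cdot\xi_j)/(r\cdot\xi_j)$, so that
$c_j=\frac14+O(\eps_1+u)$. Then
\begin{equation}\label{diag}
\sum_j\alpha_j^2b_j\cos^2\Theta_j=\Gamma r+\sum_jb_j^\perp\cos2\Theta_j,
\qquad\Gamma=1+\sum_jc_j\cos2\Theta_j ,
\end{equation}
where $b_j^\perp=\frac12\alpha_j^2b_j-c_jr$ is orthogonal to $\xi_j$. Since
$\Gamma=\frac12\sum_j\cos^2\Theta_j+O(\eps_1+u)$, we have
$\frac1{20}\le\Gamma\le3$.

\step{Step 2. One stage.} Put $\theta=1-\frac1{2000}$. Let $\Phi$ be of class
$C^1$, and let $R$ be continuous, of bounded support and zero on the wall.
Suppose that $|R|\le\eta$, and that on the compact set $\{|R|\ge\eta/4\}$
\begin{equation}\label{stagehyp}
0<u\le2u_1,\qquad\eta\le u^6,\qquad|r+s|\le2\eps_1\sqrt u .
\end{equation}
We construct a function $w$ and a field $U$, smooth, compactly supported in
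$\{|R|>\eta/4\}$ and as small as we please in $C^0$, such that the field $R'$
defined by
\[
A(\nabla\Phi+\nabla w)+R'=A(\nabla\Phi)+R+\curl U
\]
satisfies, on $\{|R|>\eta/4\}$,
\begin{equation}\label{stage}
|\nabla w|\le C\sqrt\eta,\qquad\frac\eta8\le|R'|\le\theta\eta,\qquad
\Big|\frac{R'}{|R'|}-r\Big|\le\frac{C\sqrt\eta}u .
\end{equation}

Take a partition of unity $\sum_Q\chi_Q^2=1$ subordinate to a grid of cubes of
side $2\ell$, each of which overlaps $26$ others. Keep only the $\chi_Q$ whose
support meets $K=\{|R|\ge\eta/2\}$. For small $\ell$ their supports lie in
$\{|R|>\eta/4\}$. In each cube freeze $p=\nabla\Phi$ and $r$ at a point of $K$,
and take the four waves of Step 1. Choose the vectors $\omega_1$ one cube at a
time, so that the vectors $\omega_j$ of overlapping cubes stay an absolute
distance $c>0$ apart. This is possible because at most $104$ earlier vectors
have to be avoided, and each excludes a set of angles of measure $O(c)$. Set
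\[
w_1=\lambda^{-1}\sqrt{\eta/48}\,\sum_{Q,j}\chi_Q\,\alpha_{Q,j}\sin\Theta_{Q,j}.
\]

Call an error negligible if it can be made uniformly small by taking first
$\ell$ small and then $\lambda$ large. Errors due to freezing coefficients or
to differentiating cutoffs are negligible, since $\nabla\Phi$ and $r$ are
uniformly continuous and $u$ has a positive lower bound on the set considered.
Write $F\approx G$ if $F-G$ is a negligible error plus the curl of a smooth
field of size $O(\lambda^{-1})$, both supported in the chosen cubes. If
$v\perp\kappa\ne0$ are constant vectors and $\chi$ is a product of our cutoffs,
then
\begin{equation}\label{rule}
\chi\,v\cos(\lambda\kappa\cdot x+\text{const})\approx0 .
\end{equation}
Indeed, use the potential
$\lambda^{-1}|\kappa|^{-2}\chi\,(v\times\kappa)\sin(\lambda\kappa\cdot x+\text{const})$.

By (\ref{null}), $A'(p)\xi_j\perp\xi_j$, so
$A'(\nabla\Phi)\nabla w_1\approx0$. By (\ref{diag}) and (\ref{rule}), the
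diagonal terms of $\frac12A''[\nabla w_1,\nabla w_1]$ are
$\approx\frac\eta{48}\bar\Gamma r$, where $\bar\Gamma=\sum_Q\chi_Q^2\Gamma_Q$.
We have $0\le\bar\Gamma\le3$, and $\bar\Gamma\ge\frac1{20}$ on $K$.

Up to negligible errors, the other quadratic terms have the form
$\chi_Q\chi_{Q'}v\cos(\Theta\pm\Theta')$. Here $\Theta,\Theta'$ belong to two
different waves $\xi,\xi'$, and $v$ is a constant vector with $|v|\le C\eta$.
Put $\kappa=\xi\pm\xi'$. By (\ref{null}) and the separation of the directions,
$|A'(p)\kappa\cdot\kappa|\ge cu$ when $\ell$ is small. Let $w_2$ be the sum,
over these terms, of
\[
-\lambda^{-1}\chi_Q\chi_{Q'}\,\frac{v\cdot\kappa}{A'(p)\kappa\cdot\kappa}\,
\sin(\Theta\pm\Theta').
\]
By (\ref{rule}), $A'(\nabla\Phi)\nabla w_2$ cancels these terms in the sense of
$\approx$. Also $|\nabla w_2|\le C\eta/u\le C\sqrt\eta$.

Put $w=w_1+w_2$, and let $U$ collect the vector potentials. Taylor's formula
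gives
\[
R'=\Big(|R|-\frac\eta{48}\bar\Gamma\Big)r+O\Big(\frac{\eta^{3/2}}u\Big)
\qquad\text{on }\{|R|>\eta/4\}.
\]
The coefficient of $r$ lies between $\frac3{16}\eta$ and
$(1-\frac1{960})\eta$. Since $\sqrt\eta/u\le u^2$ is small, (\ref{stage})
follows. Outside $\{|R|>\eta/4\}$ we have $R'=R$, so $|R'|\le\theta\eta$
everywhere.

\step{Step 3. Iteration.} Apply Step 2 repeatedly, with
$\eta=\eta_n=\theta^n\max|R|$. We must check (\ref{stagehyp}) at each stage.
Fix a point $x$, and let $u$ and $R$ denote the original values there. If
$R=0$, nothing ever changes at $x$. Otherwise nothing changes before the first
index $n_0$ with $|R|\ge\eta_{n_0}/4$, and (\ref{stagehyp}) is not needed at
$x$ before then. For $n\ge n_0$ we have $\eta_n\le4|R|\le4u^8$. By
(\ref{stage}), the total change of the velocity at $x$ is at most
\[
C\sum_{n\ge n_0}\sqrt{\eta_n}\le C|R|^{1/2}\le Cu^4,
\]
and the total change of the direction of the defect is at most $Cu^3$. For
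small $u_1$ these bounds preserve (\ref{stagehyp}), by induction on $n$.

The velocities converge uniformly, and the defects tend to zero uniformly.
Choose the $C^0$ norms of the functions $w$ and the fields $U$ with sum at most
$\eps$. Each $\curl U\equiv0$, because $U$ has compact support in $D$. Passing
to the limit proves the proposition.
\end{pf}

\noindent{\bf Proof of Theorems \ref{ThNozzle}--\ref{ThRelaxed}:}
If $\hat m$ is the area of a flat throat, the bound $m\le|\Sigma|$ gives (a)
and excludes (b). In all other cases Proposition \ref{PropCrit} applies. Let
$m>\hat m$ be close to $\hat m$, and let $(\Phi,R)$ be the pair from Section 5.
The field $R$ does not vanish identically. Otherwise $\Phi$ would be a
subsonic-sonic flow, and $m$ would belong to $\cM$.

By (\ref{cone}) and the smallness of $u$, Proposition \ref{PropCI} applies. The
functions $\Phi^\eps$ satisfy $A(\nabla\Phi^\eps)\equiv0$, so they are flows.
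Their velocity equals $\nabla\Phi$ wherever $R=0$. Thus they have the required
far fields and, in a nozzle, mass flux $m$. Where $R\ne0$,
\[
|\nabla\Phi^\eps-\nabla\Phi|\le Cu^{P/2}\le\min\big(u/2,\;C|m-\hat m|^{P/4}\big).
\]
So the flows are transonic, and the last sentence of Theorem \ref{ThRelaxed}
holds. They have the same subsonic region as $\Phi$, where they are smooth by
elliptic regularity.

As $\eps\to0$, we have $\Phi^\eps\to\Phi$ uniformly and
$A(\nabla\Phi^\eps)\to A(\nabla\Phi)+R$ in distributions. If only finitely many
different velocities occurred, one of them would be $\nabla\Phi$ along a
sequence $\eps\to0$. This would force $R=0$. Hence there are infinitely many
flows.

Finally, fix $m$ and $\delta_0$, and replace $D$ by $\Psi(D)$. Start the
iteration from $\Phi_0\circ\Psi^{-1}$. The transformation
$F\mapsto(D\Psi\,F/\det D\Psi)\circ\Psi^{-1}$ preserves the relation
$F\equiv0$. So the initial error changes by a field of bounded support which
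tends to zero in $H^{8P}$ as $\Psi$ tends to the identity. The estimates needed
to close the iteration involve only finitely many derivatives of the wall and
of $\Phi_0$, and (\ref{transv}) is stable. Section 5 therefore applies in
$\Psi(D)$, with uniform constants, and gives a pair $(\Phi,R)$ there. If $R$
vanished identically along a sequence $\Psi_n\to\mathrm{id}$, then
(\ref{limit}) would give in the limit a subsonic-sonic flow in $D$ realizing
$m>\hat m$. This is impossible. So $R$ is nontrivial for $\Psi$ near the
identity, and the preceding argument applies in $\Psi(D)$.
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, {\it Fourier Analysis
and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{Bers} L. Bers, {\it Mathematical Aspects of Subsonic and Transonic
Gas Dynamics}, Wiley, 1958.

\bibitem{Bony1} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et
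unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es, {\it Ann. Inst. Fourier} 19 (1969), 277--304.

\bibitem{Bony2} J.-M. Bony, Calcul symbolique et propagation des singularit\'es
pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, {\it Ann.
Sci. \'Ecole Norm. Sup.} 14 (1981), 209--246.

\bibitem{CDSW} G.-Q. Chen, C. M. Dafermos, M. Slemrod and D. Wang, On
two-dimensional sonic-subsonic flow, {\it Comm. Math. Phys.} 271 (2007),
635--647.

\bibitem{CSW} G.-Q. Chen, M. Slemrod and D. Wang, Vanishing viscosity method
for transonic flow, {\it Arch. Ration. Mech. Anal.} 189 (2008), 159--188.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., Dissipative continuous
Euler flows, {\it Invent. Math.} 193 (2013), 377--407.

\bibitem{DO} G. Dong and B. Ou, Subsonic flows around a body in space, {\it
Comm. Partial Differential Equations} 18 (1993), 355--379.

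\bibitem{DXY} L. Du, Z. Xin and W. Yan, Subsonic flows in a multi-dimensional
nozzle, {\it Arch. Ration. Mech. Anal.} 201 (2011), 965--1012.

\bibitem{HWW} F. Huang, T. Wang and Y. Wang, On multi-dimensional
sonic-subsonic flow, {\it Acta Math. Sci. Ser. B} 31 (2011), 2131--2140.

\bibitem{KN} J. J. Kohn and L. Nirenberg, Degenerate elliptic-parabolic
equations of second order, {\it Comm. Pure Appl. Math.} 20 (1967), 797--872.

\bibitem{LTU} P.-L. Lions, N. S. Trudinger and J. Urbas, The Neumann problem
for equations of Monge--Amp\`ere type, {\it Comm. Pure Appl. Math.} 39 (1986),
539--563.

\bibitem{M1} C. S. Morawetz, On the non-existence of continuous transonic flows
past profiles I--III, {\it Comm. Pure Appl. Math.} 9 (1956), 45--68; 10 (1957),
107--131; 11 (1958), 129--144.

\bibitem{M2} C. S. Morawetz, On a weak solution for a transonic flow problem,
{\it Comm. Pure Appl. Math.} 38 (1985), 797--817.

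\bibitem{Moser} J. Moser, A new technique for the construction of solutions of
nonlinear differential equations, {\it Proc. Nat. Acad. Sci. U.S.A.} 47 (1961),
1824--1831.

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, {\it Ann. of Math.} 60
(1954), 383--396.

\bibitem{SYFS} H. Sobieczky, N. J. Yu, K.-Y. Fung and A. R. Seebass, New method
for designing shock-free transonic configurations, {\it AIAA J.} 17 (1979),
722--729.

\bibitem{WX1} C. Wang and Z. Xin, Smooth transonic flows of Meyer type in de
Laval nozzles, {\it Arch. Ration. Mech. Anal.} 232 (2019), 1597--1647.

\bibitem{WX2} C. Wang and Z. Xin, Regular subsonic-sonic flows in general
nozzles, {\it Adv. Math.} 380 (2021), 107578.

\bibitem{WeX} S. Weng and Z. Xin, Some three dimensional smooth transonic flows
for the steady Euler equations with an external force, {\it Comm. Math. Phys.}
407 (2026), article 95.

\bibitem{XX1} C. Xie and Z. Xin, Global subsonic and subsonic-sonic flows
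through infinitely long nozzles, {\it Indiana Univ. Math. J.} 56 (2007),
2991--3024.

\bibitem{XX2} C. Xie and Z. Xin, Global subsonic and subsonic-sonic flows
through infinitely long axially symmetric nozzles, {\it J. Differential
Equations} 248 (2010), 2657--2683.

\end{thebibliography}

\end{document}
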